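\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}\def\A{{\mathbb A}}\def\cL{{\mathcal L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}

\title{Formal loops and algebraic cycles in the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We deform the cycle complex of a formal loop space and use it to compare algebraic cycles on birational varieties which need not be $K$-equivalent. We show that if a smooth projective variety $X$ is reached from a smooth projective variety $Y$ by a minimal model program with ample scaling, then the integral Chow motive of $X$ is a direct summand of a finite sum of Tate twists of the motive of $Y$. The dimension and the singularities of the intermediate steps are arbitrary. For any smooth minimal model we prove the same in integral cohomology. Hence the conjectures on algebraic cycles which Teh showed to be $K$-statements also descend to these models.
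\end{abstract}

\section{Introduction}
Kontsevich's motivic integration shows that $K$-equivalent smooth projective varieties have equal Hodge numbers. Teh \cite{Teh} extended this to the dimensions $T_{p,k}$ of the images of Lawson homology in singular homology, which include the dimensions of the spaces of algebraic classes. He deduced that the Friedlander--Mazur, Friedlander--Lawson, Grothendieck standard and generalized Hodge conjectures are $K$-statements (for the last see also \cite{AK}). Motivic integration is a method of counting, and this limits it in two ways. It gives equalities only when the canonical class does not change. It also needs finite dimensional invariants: for the Lawson homology groups themselves, \cite[Section 5]{Teh} assumes finiteness for both varieties and for all strata of a common resolution, and obtains equalities of Euler characteristics.

In this paper we let the canonical class drop, and we construct correspondences instead of counting. Suppose that a smooth $n$-fold $X$ occurs in a minimal model program, with scaling by an ample divisor, of a smooth projective variety $Y$. Our main result, Theorem \ref{main}, is an identity
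\begin{equation}\label{diag}
\Delta_X=\sum_{i}\psi_i\circ\varphi_i,\qquad
\varphi_i\in CH^{n-e_i}(X\times Y),\quad \psi_i\in CH^{n+e_i}(Y\times X),\quad e_i\geq 0,
\end{equation}
with finitely many terms, in the Chow group with integer coefficients. It applies in particular when $K_X$ is ample and $Y$ is any smooth birational model. Finiteness of Lawson homology and of higher Chow groups now passes from $Y$ to $X$ and need not be assumed. For a flip between smooth varieties, the total Chow group of $X$ is a direct summand of that of $Y$.

If $X$ is an arbitrary smooth minimal model of $Y$, possibly over a base, we prove (\ref{diag}) in integral cohomology, together with the inequalities
$$\sum_{i\geq0}T_{p+i,k+2i}(X)\leq\sum_{i\geq0}T_{p+i,k+2i}(Y).$$
For two minimal models these give back Teh's equalities. In all these cases the four conjectures above, and also the integral Hodge conjecture, pass from $Y$ to $X$.

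Wang introduced the $K$-partial order, proved that smooth minimal models minimize $H^2$ \cite{W1}, and conjectured that $K$-equivalent varieties have isomorphic Chow motives \cite{W2}. Integral cohomology groups are known to be invariant under $K$-equivalence (see \cite{SS} and its references). Apart from birational morphisms, the comparisons of Chow motives in the literature concern special maps, such as ordinary flops \cite{LLW}, standard flips \cite{J} and birational maps of hyperk\"ahler varieties \cite{Ri}. The analogous prediction for derived categories \cite{Kaw} is false for general $K$-inequalities \cite{ZZ}.

The idea of recovering $X$ and $Y$ from the loops on a common affine open subset is due to McLean \cite{McL}, who used Floer theory for Calabi--Yau manifolds. Quantum cohomology is applied to birational maps in \cite{KKPY}. Our differential imitates the deformation of symplectic cohomology by a boundary divisor (see \cite{PS}). Budur \cite{Bu} has studied the undeformed renormalized homology of formal loop spaces. We use the structure of these spaces found by Drinfeld \cite{Dr} and the idea of factorization from \cite{KV}.

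In Section 2 we set up cycle complexes of loop spaces, and in Section 3 we deform their differential. The deformed complex has two filtrations, whose graded pieces are the cycle complexes of the arc spaces of $X$ and of $Y$. We prove the main result in Section 4, treat minimal models in Section 5, and give the applications in Section 6. We do not prove Wang's conjecture, and we do not remove the Tate twists from (\ref{diag}); see Remark \ref{limits}.

\section{Formal loops}
\subsection{Cycle complexes}
We work over $\C$. For a scheme $W$ of finite type, let
$$C(W)=\bigoplus_{w\in W}K^M_*(\kappa(w))$$
be Rost's cycle complex \cite{Ro}, with differential $\partial$ and homology $A(W)$. We call its elements chains. The part of $A(W)$ coming from $K_0^M$ is $CH(W)$. If $W'\subset W$ is locally closed, then $C(W')$ is a direct summand of the group $C(W)$, and its differential is $\partial$ followed by the projection. Flat pull-back is a map of complexes, and it is a quasi-isomorphism for affine bundles \cite[Proposition 8.6]{Ro}.

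By a pro-variety we mean a limit $W=\varprojlim W_m$ of schemes of finite type whose transition maps are torsors under vector bundles. We put $C(W)=\varinjlim C(W_m)$. A cylinder in $W$ is the preimage of a locally closed subscheme of some $W_m$. An example of a pro-variety is the arc space $JV=\varprojlim J_mV$ of a smooth variety $V$, and $A(JV\times T)=A(V\times T)$. Here and below, $T$ is an auxiliary scheme of finite type and pure dimension.

We call a morphism $W\to W'$ of pro-varieties smooth if all the maps $W\to W'_{m'}$ are formally smooth. Since $W\to W_m$ is surjective on points with values in any ring, the induced maps $W_m\to W'_{m'}$ are then smooth, and we get a pull-back $C(W')\to C(W)$. Isomorphisms are smooth, so $C(W)$ does not depend on the presentation of $W$.

\subsection{Loop spaces}
Let $U$ be an affine variety with an \'etale map $x:U\to\A^n$. We can write $U=\{P(x,w)=0\}\subset\A^{n+n'}$, where $P$ has $n'$ components and $Q\,\partial_wP\equiv1\pmod P$ for some polynomial matrix $Q$.

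For a monic $p\in R[t]$, let $R_p$ be the $p$-adic completion of $R[t]$. An element of $R_p[1/p]$ is uniquely a series $\sum_{i\gg-\infty}h_ip^i$ with $\deg h_i<\deg p$.

\begin{definition}
Let $B$ be a scheme of finite type and let $p\in\mathcal O(B)[t]$ be monic. An $R$-point of $\cL(B,p)$ is an $R$-point of $B$ together with a loop $\gamma\in U(R_p[1/p])$. We put $\cL U=\cL(\Spec\C,t)$.
\end{definition}

The following is Drinfeld's argument \cite[Section 6]{Dr} with parameters.

\begin{lemma}
Let $\cL^N\subset\cL(B,p)$ be the closed part where $x$ and $w$ have poles of order at most $N$. For $m\gg N$, translation of $x$ by $p^mR_p^n$ lifts to an action on $\cL^N$, which makes it a trivial torsor over a scheme $\cL^N_m$ of finite type. Hence $\cL^N$ is a pro-variety.
\end{lemma}

\begin{proof}
Newton's iteration $w\mapsto w-QP$ gives a constant $c=c(N)$ with the following property. If $x,w$ have poles of order at most $N$ and $P(x,w)\equiv0\bmod p^l$ with $l\geq2c$, then there is a unique solution $(x,w')$ with $w'\equiv w\bmod p^c$, and it satisfies $w'\equiv w\bmod p^{l-c}$. This defines the action.

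The loops for which $x$ has no terms $h_ip^i$ with $i\geq m$ form a slice for the action. Consider the scheme of pairs $(x,w)$ with terms only in the range $-N\leq i<m$ and with $P(x,w)\equiv0\bmod p^{2c}$. It is of finite type. Truncation and Newton's iteration make the slice a retract of it, hence a closed subscheme.
\end{proof}

We put $C(\cL(B,p)\times T)=\varinjlim_N C(\cL^N\times T)$. We normalize dimensions by subtracting $nm\deg p$ from the dimension in $\cL^N_m\times T$. We need two facts, both compatible with chains and dimensions. If each of $p,p'$ divides a power of the other, then $\cL(B,p)=\cL(B,p')$. If $p,p'$ have no common root, then
\begin{equation}\label{fact}
\cL(B,pp')=\cL(B,p)\times_B\cL(B,p').
\end{equation}

\subsection{Loops with prescribed contact}
From now on $\phi:Y\dashrightarrow X$ is a birational map of smooth projective $n$-folds, and $V$ stands for either of them. Choose a common affine open subset $U$ with an \'etale map $x:U\to\A^n$, so small that each $V\setminus U$ supports an effective ample divisor. Any smaller affine open subset will also do.

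Let $I_V$ be the set of valuations $v$ of $\C(U)$ given by the prime components $D_v$ of $V\setminus U$, and let $I=I_X\cup I_Y$. Let $k_v$ be the order of $dx_1\wedge\dots\wedge dx_n$ along $D_v$. We take $K_V=\sum_{v\in I_V}k_vD_v$, and we put
$$k(\mu)=\sum_{v\in I}k_v\mu_v\qquad(\mu\in\Z^I).$$

For $\mu\in\N^I$, let $B_\mu$ be the affine space of families $(q_v)_{v\in I}$ of monic polynomials of degrees $\mu_v$. Put $q=\prod q_v$. The origin of $B_\mu$ is the point $(t^{\mu_v})$.

\begin{definition}
For $\nu\in\N^{I_V}$, let $J^\nu V\subset JV$ be the cylinder where $\gamma^*D_v=(t^{\nu_v})$ for all $v\in I_V$. Let
$$Z^V_\nu\subset\cL(B_\nu,q),\qquad\widetilde Z^V_\nu\subset\cL(B_\nu,tq)$$
consist of the loops which extend to a map $\gamma$ from $\Spec R_q$, respectively $\Spec R_{tq}$, to $V$ with $\gamma^*D_v=(q_v)$ for all $v\in I_V$. Let $\rho:\widetilde Z^V_\nu\to JV$ be the expansion at $t=0$.
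\end{definition}

\begin{lemma}\label{contact}
\begin{enumerate}
\item $Z^V_\nu$ and $\widetilde Z^V_\nu$ are smooth cylinders of pure dimension $-k(\nu)$, and $\rho$ is smooth.
\item Each $J^\nu V$ is a cylinder in $\cL U$, and as groups
$$C(\cL U\times T)=\bigoplus_\nu C(J^\nu V\times T)=C(JV\times T).$$
A point of $J^\nu V\times T$ of codimension $c$ in $JV\times T$ has normalized dimension $\dim T-c-k(\nu)$.
\item Let $E\subset V\setminus U$ be closed of codimension at least $2$ in $V$. The points for which $q$ is squarefree and $\gamma$ avoids $E$ are dense in $Z^V_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p$ be $q$ or $tq$. The group of divisors supported on $V\setminus U$ is generated by finitely many effective very ample divisors $A=\sum A_vD_v$. Our condition says that, for each of them, the elements
$$h(\gamma)\prod q_v^{A_v},\qquad h\in H^0(V,A)\subset\mathcal O(U),$$
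lie in $R_p$ and generate the unit ideal. It forces the poles of $\gamma$ to be bounded. It is then a locally closed condition on finitely many coefficients, so it defines a cylinder.

Let $R\to\bar R$ be surjective with square-zero kernel, and let $((\bar q_v),\bar\gamma)$ be an $\bar R$-point. The ring $R_p$ does not depend on the choice of monic lifts of the $\bar q_v$. Since $V$ is smooth, $\bar\gamma$ lifts to $\gamma:\Spec R_p\to V$, and when $p=tq$ we may prescribe the lift modulo any given power of $t$. The ideal $\gamma^*D_v$ is generated by a lift of $\bar q_v$. By Weierstrass division it is generated by a unique monic lift $q_v$. This proves the smoothness assertions.

The same argument identifies the tangent space at a closed point with $\gamma^*T_V$. The tangent space at level $m$ is its quotient by the lattice spanned by the $p^m\partial/\partial x_i$. Taking determinants, this quotient has length $nm\deg p-k(\nu)$.

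(2) The fibre of $\widetilde Z^V_\nu$ over the origin is $\rho^{-1}(J^\nu V)$, and $\rho$ maps it isomorphically onto $J^\nu V$. With (1), this gives the first assertion and the formula for the dimension. Since $V$ is proper, the $J^\nu V$ partition $\cL U$. The generic point of an irreducible cylinder in $JV\times T$ has finite contact with $V\setminus U$. This gives the two decompositions.

(3) The arcs which are centred in $E$, or have order at least $2$ along the reduced divisor $V\setminus U$, have codimension at least $2$ in $JV$. Over $\{q(0)=0\}$ we have $Z^V_\nu=\widetilde Z^V_\nu$. So by (1), the points of $Z^V_\nu$ which have such a germ at $t=0$ have codimension at least $2$. Their translates under $t\mapsto t+c$ cover the complement of the set in question, which therefore has codimension at least $1$.
\end{proof}

\begin{definition}
Let $\mu\in\N^I$. Over the open part of $B_\mu$ where $q$ is squarefree, use (\ref{fact}) to form the product over $v\in I$ of the cylinders $Z^{V}_{\mu_v v}$, where $V$ is chosen with $v\in I_V$. We denote by $Z_\mu$ the resulting cycle on $\cL(B_\mu,q)$.
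\end{definition}

This cycle is nonzero and has pure dimension $-k(\mu)$. If $v\in I_X\cap I_Y$, then $\phi$ is an isomorphism at the generic point of $D_v$. So Lemma \ref{contact}(3) shows that $Z_\mu$ does not depend on the choices, and that $Z_\mu=[Z^V_\mu]$ for $\mu\in\N^{I_V}$.

\section{The deformed differential}
\subsection{Construction}
\begin{definition}
Let $\sigma\in C(\cL U\times T)$ and $\mu\in\N^I$. Over $\{q(0)\neq0\}$ we have $\cL(B_\mu,tq)=\cL U\times\cL(B_\mu,q)$. Let $\sigma\star\mu\in C(\cL(B_\mu,tq)\times T)$ be the chain $\sigma\times Z_\mu$ on this open part. Let
$$\partial_\mu\sigma\in C(\cL U\times T)$$
be the component of $\partial(\sigma\star\mu)$ over the origin of $B_\mu$.
\end{definition}

Thus $\partial_0=\partial$, and $\partial_\mu$ changes dimensions by $-1-k(\mu)$. If $a+b=\mu$, we embed $B_b$ in $B_\mu$ by $q_v\mapsto t^{a_v}q_v$, and we regard $\sigma\star b$ as a chain over $B_\mu$. It lies over the stratum where $\ord_{t=0}q_v=a_v$ for all $v$.

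\begin{proposition}\label{boundary}
We have $\partial(\sigma\star\mu)=\sum_{a+b=\mu}(\partial_a\sigma)\star b$.
\end{proposition}

\begin{proof}
We compare the components over the stratum indexed by $a$. The multiplication map $B_a\times B_b\to B_\mu$ is \'etale on the open set of pairs $(q',q'')$ for which $tq'$ and $q''$ have no common root. There the preimage of the stratum is the product of the origin with $\{q''(0)\neq0\}$, and it maps isomorphically onto the stratum. By (\ref{fact}), the pull-back of $\sigma\star\mu$ is $(\sigma\star a)\times Z_b$. Its boundary is $\partial(\sigma\star a)\times Z_b$, whose component over the stratum is $(\partial_a\sigma)\star b$.
\end{proof}

We introduce symbols $u^\mu$ for $\mu\in\Z^I$ and define
$$D(\sigma u^\mu)=\sum_{a\in\N^I}(\partial_a\sigma)\,u^{\mu+a}.$$
For each $\mu\in\N^I$, consider the map
\begin{equation}\label{embed}
\bigoplus_{0\leq a\leq\mu}C(\cL U\times T)\,u^a\longrightarrow C(\cL(B_\mu,tq)\times T),
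\qquad\sigma u^a\longmapsto\sigma\star(\mu-a).
\end{equation}
It is injective. Indeed the summands go to different strata, and $\sigma$ is recovered from $\sigma\times Z_{\mu-a}$ by specializing at a smooth closed point of $Z_{\mu-a}$. By Proposition \ref{boundary} it carries the truncation of $D$ to $\partial$. Hence $D^2=0$.

\subsection{Two filtrations}
For a $\Q$-divisor $A$ supported on $V\setminus U$, put
$$\chi_A(d)=\sum_{v\in I}d_v\ord_v(A),$$
where $\ord_v(A)$ is computed from a local equation at the centre of $v$ on $V$. Let $\mathsf P_V\subset\Z^I$ be the monoid defined by the conditions
$$\chi_A(d)\geq0\ \text{ for all ample such }A,\qqu d_v\geq0\ \text{ for }v\notin I_V.$$
We write $d\preceq_Vd'$ if $d'-d\in\mathsf P_V$. Since ampleness is an open condition, a form
\begin{equation}\label{proper}
\chi_A+\sum_{v\notin I_V}c_vd_v\qquad(A\text{ ample},\ c_v>0)
\end{equation}
is positive on $\mathsf P_V\setminus\{0\}$ and has finite sublevel sets on $\mathsf P_V$. In particular $\preceq_V$ is a partial order with finite intervals.

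\begin{definition}
A cell is a nonempty cylinder $P=J^\nu X\cap J^{\nu'}Y$ together with some $\mu\in\Z^I$. Its chains are the elements of $C(P\times T)u^\mu$. Its defects are
$$d^X=\mu-\nu,\qquad d^Y=\mu-\nu'.$$
We order cells by the product of the orders $\leq,\preceq_X,\preceq_Y$ on $(\mu,d^X,d^Y)$. If $\sigma$ has dimension $l$, the degree of $\sigma u^\mu$ is $\dim T-l-k(\mu)$.
\end{definition}

By Lemma \ref{contact}(2), for both values of $V$ we have
\begin{equation}\label{degree}
\text{degree}=(\text{codimension in }JV\times T)-k(d^V).
\end{equation}

\begin{proposition}\label{filtration}
\begin{enumerate}
\item $D$ raises the degree by one, and it takes chains on a cell to chains on larger or equal cells.
\item The chains with a given value of $d^V$ form a copy of $C(JV\times T)$, and the part of $D$ which preserves $d^V$ is the differential of this complex.
\item Every cell satisfies $d^Y\preceq_Xd^X$.
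\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be very ample and supported on $V\setminus U$. For $h\in H^0(V,A)$ we have $v(h)\geq-\ord_v(A)$ for all $v\in I$. For $\gamma\in J^\nu V$ we have
\begin{equation}\label{order}
\min_h\ord_th(\gamma)=-\chi_A(\nu).
\end{equation}

(1) The assertion on degrees is clear. Let $\sigma$ lie on $J^\nu V\times T$. On the support of $\sigma\star a$, the series
$$t^{\chi_A(\nu)}\,h(\gamma)\prod_{v\in I}q_v^{\ord_v(A)}$$
have no poles. This is a closed condition. So if $\partial_a\sigma$ has a component on $J^{\nu_1}V\times T$, then (\ref{order}) gives $\chi_A(a+\nu-\nu_1)\geq0$. The vector $a+\nu-\nu_1$ is the change in $d^V$. Its coordinate at $v\notin I_V$ is $a_v\geq0$, so it lies in $\mathsf P_V$.

(2) The first assertion is Lemma \ref{contact}(2). With the notation above, $d^V$ is preserved exactly when $\nu_1=\nu+a$, and then $a\in\N^{I_V}$. Consider $\rho:\widetilde Z^V_{\nu+a}\to JV$. The preimage of $J^\nu V$ is the part over the stratum indexed by $\nu$. By (\ref{fact}) it is the product of $J^\nu V$ with the open part $\{q(0)\neq0\}$ of $Z^V_a$. Hence $\rho^*\sigma=\sigma\star a$. Since $\rho^*$ commutes with the differentials, the component of $\partial_a\sigma$ on $J^{\nu+a}V\times T$ equals that of the boundary of $\sigma$ in $JV\times T$. Contact orders are upper semicontinuous, so this accounts for the whole boundary.

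(3) Take $V=X$ and $\gamma\in J^\nu X\cap J^{\nu'}Y$. Computing on $Y$, we get $\ord_th(\gamma)\geq-\chi_A(\nu')$. So $\chi_A(\nu'-\nu)\geq0$ by (\ref{order}). Also $\nu'_v-\nu_v=\nu'_v\geq0$ for $v\notin I_X$.
\end{proof}

\subsection{Correspondences}
We call a subset of a partially ordered set convex if it contains everything lying between two of its elements.

\begin{definition}
A region is a convex set $\Sigma$ of cells such that, for $V=X$ or for $V=Y$, the defect $d^V$ takes only finitely many values on the cells of $\Sigma$ above any given cell. Let $C(\Sigma\times T)$ be the direct sum of the groups of chains of these cells, with the differential induced by $D$. Let $A(\Sigma\times T)$ be its homology, and let $CH(\Sigma\times T)$ be the part coming from $K_0^M$.
\end{definition}

The codimension of $J^\nu V$ in $JV$ tends to infinity with $\nu$ (see \cite{DL}). By compactness of the constructible topology, each $J^\nu V$ contains only finitely many of the cylinders $P$. So by (\ref{degree}), only finitely many cells of $\Sigma$ above a given one carry chains of a given degree, and the definition makes sense.

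An upward closed subset of a region gives a subcomplex, and a downward closed subset gives a quotient complex. For $B\subset\Z^I$, let $\Omega^V_B$ be the set of cells with $d^V\in B$. We call $B$ admissible for $V$ if it is finite and $\preceq_V$-convex, or is of the form $\{d\preceq_Vd_0\}$. Then $\Omega^V_B$ is a region.

\begin{proposition}
For smooth projective $T,T'$ there is a bilinear pairing
$$A(T\times T')\times A(\Sigma\times T)\to A(\Sigma\times T'),\qquad(\alpha,z)\mapsto\alpha\circ z.$$
It satisfies $\alpha\circ(\beta\circ z)=(\alpha\circ\beta)\circ z$ for Chow correspondences $\alpha,\beta$, and it commutes with the above maps between regions. On a single cell, and on $\Omega^V_{\{d\}}$, it is the usual composition of correspondences.
\end{proposition}

\begin{proof}
Consider proper push-forward and flat pull-back in the variable $T$, multiplication by units on $T$, and external product with chains on a further factor. These operations preserve cells and commute with $\star$. For $T_1\subset T$ closed, the chains over $T_1$ form a subcomplex, and this defines a boundary map. The injective chain maps (\ref{embed}) carry all these operations to the usual ones. Every identity of chain level among them which holds on $C(W\times T)$ for all schemes $W$ therefore holds on $C(\Sigma\times T)$.

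Pull-back along a vector bundle over $T$ is a quasi-isomorphism on each cell. By the finiteness noted above, it is a quasi-isomorphism on the subcomplex lying above finitely many cells, and hence on $C(\Sigma\times T)$.

These are the ingredients of Rost's construction of pull-backs along morphisms of smooth varieties by deformation to the normal cone, and of his proofs of functoriality, base change and the projection formula \cite[Sections 10--12, 14]{Ro}. So all of this applies in the variable $T$. We define $\alpha\circ z$ by pulling back $z\times\alpha$ along the diagonal of $T$ and pushing forward along $T\times T'\to T'$. Associativity follows from those three properties by the usual computation.
\end{proof}

The cylinder $JU$, with $\mu=d$, is a cell with $d^X=d^Y=d$. The graph of the projection $JU\to V$ is a cycle on it, with $T=V$. We denote its class by
$$\Gamma^V_d\in CH(\Sigma\times V),$$
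and we take this to be zero if the cell is not in $\Sigma$. It has degree $n-k(d)$.

\begin{theorem}\label{basis}
Let $B$ be admissible for $V$, and let $T$ be smooth and projective. Every $z\in CH(\Omega^V_B\times T)$ is uniquely a finite sum
$$z=\sum_{d\in B}z_d\circ\Gamma^V_d,\qquad z_d\in CH(V\times T).$$
If $z$ has degree $m$, then $z_d$ has codimension $m+k(d)$. If $z$ is supported where $d^V\succeq_Vd_1$, then $z_d=0$ unless $d\succeq_Vd_1$.
\end{theorem}

\begin{proof}
We show that $(z_d)\mapsto\sum z_d\circ\Gamma_d^V$ is an isomorphism $\bigoplus_BA(V\times T)\to A(\Omega^V_B\times T)$. If $B=\{d\}$, then by Proposition \ref{filtration}(2) this map is the pull-back $A(V\times T)\to A(JV\times T)$, which is an isomorphism.

If $B$ is finite, let $d$ be a minimal element. The case just treated shows that $A(\Omega^V_B\times T)\to A(\Omega^V_{\{d\}}\times T)$ is surjective in all degrees. So its kernel is $A(\Omega^V_{B\setminus\{d\}}\times T)$, and we conclude by induction. An infinite admissible set is an increasing union of finite upward closed subsets.

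The assertion on codimensions follows from (\ref{degree}). For the last assertion, expand $z$ over a finite upward closed subset of $\{d\in B\mid d\succeq_Vd_1\}$ and use uniqueness.
\end{proof}

We apply this theorem to each graph in the filtration of the other variety. This defines correspondences
$$\alpha_d\in CH^{n+k(d)}(Y\times X)\quad(d\in\mathsf P_Y),\qquad
\beta_d\in CH^{n+k(d)}(X\times Y)\quad(d\in\mathsf P_X)$$
by the expansions
\begin{equation}\label{expand}
\Gamma^X_0=\sum_{d\in B}\alpha_d\circ\Gamma^Y_d\quad\text{on }\Omega^Y_B,\qquad
\Gamma^Y_0=\sum_{d\in B}\beta_d\circ\Gamma^X_d\quad\text{on }\Omega^X_B.
\end{equation}
Here $B$ is any admissible set containing $0$, and $\alpha_d,\beta_d$ are zero outside the indicated monoids. The coefficient at $d$ does not depend on $B$, since it can be computed on the interval between $0$ and $d$. As $D$ commutes with multiplication by $u^\mu$, the translates of (\ref{expand}) hold as well.

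\section{Chow motives}
Let $f:W\to X$ and $g:W\to Y$ be a common resolution.

\begin{definition}
We say that $X$ is an adjoint model of $Y$ if $\phi^{-1}$ contracts no divisor and there is an ample $\Q$-divisor $A$ on $Y$ such that $A'=\phi_*(K_Y+A)$ is nef and $K_Y+A\geq g_*f^*A'$.
\end{definition}

Recall that if $\phi$ is a map over a base and $K_X$ is nef over that base, then $\phi^{-1}$ contracts no divisor, by the negativity lemma (see \cite{W1}).

\begin{example}\label{examples}
\begin{enumerate}
\item Every smooth variety $X$ which occurs in a $K_Y$-minimal model program with scaling of an ample divisor $H$ (see \cite{BCHM}) is an adjoint model. Take $A=\lambda H$, where $\lambda>0$ is the threshold of the step which produces $X$.
\item If $K_X$ is ample, then $X$ is an adjoint model of every $Y$ birational to it. Any sufficiently small ample $A$ works.
\item We call $\phi$ a flip if it commutes with morphisms to a projective variety $S$ over which $-K_Y$ and $K_X$ are ample. We put no condition on Picard numbers. Here we take $A=-\frac12K_Y+H$, with $H$ the pull-back of a sufficiently ample divisor on $S$.
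\end{enumerate}
\end{example}

\begin{theorem}\label{main}
Let $X,Y$ be smooth projective varieties such that $X$ is an adjoint model of $Y$.
\begin{enumerate}
\item The identity (\ref{diag}) holds in $CH^n(X\times X)$. Thus the integral Chow motive $h(X)$ is a direct summand of a finite sum $\bigoplus_ih(Y)(-e_i)$ with $e_i\geq0$.
\item There are Laurent series $\Phi\in CH^*(X\times Y)((s))$ and $\Psi\in CH^*(Y\times X)((s))$ with $\Psi\circ\Phi=\Delta_X$.
\item If $\phi$ is a flip, then we can take $\Phi\in CH^*(X\times Y)$ and $\Psi\in CH^*(Y\times X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H'$ be ample on $X$, and let $E$ be the sum of the divisors contracted by $\phi$. Adding a small multiple of $g_*f^*H'+E$ to $A$, we may assume that $A'$ is ample and that every component of $E$ has a positive coefficient in $K_Y+A-g_*f^*A'$. Shrink $U$ so that $A$ is supported on $Y\setminus U$, and put $\omega=\chi_A$. Then $I=I_Y$, and
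$$k+\omega=\chi_{A'}+\sum_{v\notin I_X}c_vd_v\qquad\text{with }c_v>0.$$
So $\omega$ is of the form (\ref{proper}) for $Y$, and $k+\omega$ is of that form for $X$.

We claim that for every $d_0\in\Z^I$,
\begin{equation}\label{inverse}
\sum_d\alpha_d\circ\beta_{d_0-d}=
\begin{cases}\Delta_X&\text{if }d_0=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
Put $c=(k+\omega)(d_0)+n$ and
$$B=\{d\mid d\preceq_Xd_0\},\qquad B'=\{d\in\mathsf P_Y\mid\omega(d)\leq c\}.$$
The set $B'$ is finite and $\preceq_Y$-convex. On $B$ we have $k+\omega\leq(k+\omega)(d_0)$. Therefore
\begin{equation}\label{finite}
d\in B\cap\mathsf P_Y\ \text{ and }\ k(d)\geq-n\quad\Longrightarrow\quad d\in B'.
\end{equation}
In particular all nonzero terms of (\ref{inverse}) have $d\in B\cap B'$.

Consider the regions
$$\Sigma=\{d^X\in B,\ d^Y\in\mathsf P_Y\},\qquad\Sigma'=\{d^X\in B,\ d^Y\in B'\}.$$
The region $\Sigma'$ is downward closed in $\Omega^Y_{B'}$ and in $\Sigma$, and $\Sigma$ is upward closed in $\Omega^X_B$. So we have maps
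$$CH(\Omega^Y_{B'}\times X)\longrightarrow CH(\Sigma'\times X)\longleftarrow CH(\Sigma\times X)\longrightarrow CH(\Omega^X_B\times X).$$
Suppose that a cell of $\Sigma$ carries a chain of degree at most $n$. Then $k(d^Y)\geq-n$ by (\ref{degree}), and $d^Y\in B$ by Proposition \ref{filtration}(3). By (\ref{finite}) the cell lies in $\Sigma'$. Hence the middle arrow is an isomorphism in degree $n$.

We can therefore carry the first expansion in (\ref{expand}) from left to right. Substituting the second expansion, we obtain in $CH(\Omega^X_B\times X)$
$$\Gamma^X_0=\sum_{d\in B\cap B'}\alpha_d\circ\Gamma^Y_d
=\sum_{d_1\in B}\Big(\sum_{d\in B\cap B'}\alpha_d\circ\beta_{d_1-d}\Big)\circ\Gamma^X_{d_1}.$$
By Theorem \ref{basis} we may compare the coefficients of $\Gamma^X_{d_0}$. This proves (\ref{inverse}).

(1) Take $d_0=0$. A nonzero term has $\omega(d)\geq0$ and $(k+\omega)(d)\leq0$, so $e=-k(d)\geq0$. The transpose of (\ref{inverse}) is then (\ref{diag}), with $\varphi=\alpha_d^t$ and $\psi=\beta_{-d}^t$.

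(2) Choose $N>0$ such that $N\omega$ is integral, and put
$$\Psi=\sum_d\alpha_d\,s^{N\omega(d)},\qquad\Phi=\sum_d\beta_d\,s^{N\omega(d)}.$$
The first is a power series. The second is a Laurent series, because $\beta_d=0$ unless $|k(d)|\leq n$, and $k+\omega$ has finite sublevel sets on $\mathsf P_X$. By (\ref{inverse}), $\Psi\circ\Phi=\Delta_X$.

(3) Use the divisor $A$ of Example \ref{examples}(3), which needs no perturbation, with $H$ supported outside $U$. The form $\chi_H$ is the same for $X$ and $Y$, and it is nonnegative on both $\mathsf P_X$ and $\mathsf P_Y$. So if $\chi_H(d_0)=0$, all indices in (\ref{inverse}) lie in $\ker\chi_H$. On this kernel $\omega=-k/2$ and $k+\omega=k/2$. Since $\alpha_d$ and $\beta_d$ vanish for $|k(d)|>n$, only finitely many of them are nonzero there. Take $\Psi=\sum\alpha_d$ and $\Phi=\sum\beta_d$, both summed over $\ker\chi_H$.
\end{proof}

\section{Minimal models}
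If $K_X$ is only nef, the sum (\ref{inverse}) may be infinite. We then truncate to a large box and estimate the contribution of its boundary.

\begin{definition}
A theory $F$ assigns to each connected smooth projective variety $T$ abelian groups $F^j(T)$, $j\in\Z$, which vanish for $j<0$. It assigns to each element of $CH^{\dim T+e}(T\times T')$ homomorphisms $F^j(T)\to F^{j+e}(T')$, additively and functorially. We say that $F$ is finite if these are linear maps of finite dimensional vector spaces over some field.
\end{definition}

\begin{theorem}\label{minimal}
Suppose that $\phi$ commutes with morphisms to a projective variety $S$, which may be a point, and that $K_X$ is nef over $S$. Then for every finite theory $F$ and every $p$,
$$\sum_{j\leq p}\dim F^j(X)\leq\sum_{j\leq p}\dim F^j(Y).$$
\end{theorem}

\begin{proof}
Let $H$ be the pull-back of an ample Cartier divisor on $S$. We may assume that it is supported outside $U$. Put $\Lambda=\ker\chi_H\subset\Z^I$. For each cell, $\chi_H(\nu)$ and $\chi_H(\nu')$ both equal the order of its arcs along $H$, so $d^X-d^Y\in\Lambda$.

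By the cone theorem $K_X+(n+1)H$ is nef. Moreover $k=\chi_{K_X}+\sum_{v\notin I_X}\delta_vd_v$, where $\delta_v>0$ is the discrepancy of $v$ over $X$. Hence
\begin{equation}\label{nef}
k\geq0\quad\text{on }\mathsf P_X\cap\Lambda.
\end{equation}
Among the forms defining $\mathsf P_X$, choose $\chi_1,\dots,\chi_r$ which restrict to a basis of the dual of $\Lambda\otimes\Q$. For $R>0$ the box
$$B=\{d\in\Lambda\mid0\leq\chi_i(d)<R\text{ for all }i\}$$
is admissible for $X$. Put $\Omega=\Omega^X_B$ and $M=\bigoplus_{d\in B}\bigoplus_{j\leq p}F^j(X)$.

Let $z=\sum z_d\circ\Gamma^X_d\in CH(\Omega\times T)$. The transposes $z_d^t$, followed by the projection to degrees at most $p$, give a map $z^\sharp:F^*(T)\to M$. We have $(\alpha\circ z)^\sharp=z^\sharp\circ\alpha^t$, and the images of the $(\Gamma^X_d)^\sharp$ span $M$. Suppose that $z$ is a cycle on one cell, of codimension $\dim T+e$ in $JX\times T$. By Theorem \ref{basis} and (\ref{nef}), each nonzero $z_d$ has codimension at least $\dim T+e$. So
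\begin{equation}\label{vanish}
z^\sharp(F^j(T))=0\qquad\text{if }j+e>p.
\end{equation}

Next we choose generators for the groups $CH(\Omega\times T)$. If $d\in B$, then the cells of $\Omega$ with $d^Y=d$ form a downward closed subset of $\Omega^Y_{\{d\}}$, by Proposition \ref{filtration}(3) and the convexity of $B$. So every class in the Chow group of this region has the form $\alpha\circ\Gamma^Y_d$.

For the other cells we make choices independent of $R$. Each $P=J^\nu X\cap J^{\nu'}Y$ is the preimage of some $P_m\subset J_mX$. By resolution of singularities and induction on dimension, there is a proper map $G^\circ\to P_m$, surjective on points over every field, with $G^\circ$ smooth and quasi-projective and $\dim G^\circ\leq\dim P_m$. Let $G$ run over the components of a smooth projective compactification of $G^\circ$. The graph gives cycles $\Gamma_G$ on $P\times G$, whose codimension in $JX\times G$ is at least $\dim G+\operatorname{codim}_{JX}P$. Since $CH(G^\circ\times T)\to CH(P_m\times T)$ is surjective, the classes $\alpha\circ\Gamma_G$ generate $CH(P\times T)$.

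It follows that $CH(\Omega\times T)$ is generated by the composites of correspondences with the following classes:
\begin{enumerate}
\item[(a)] the $\Gamma^Y_d$ with $d\in B$;
\item[(b)] the $\Gamma_G$ on cells with $d^X\in B$ and $d^Y\notin B$.
\end{enumerate}
Indeed, take a cycle of a given degree and a minimal value $d$ of $d^Y$ on its support. If $d\in B$, subtracting a class of type (a) removes all cells with $d^Y=d$ from the support. If $d\notin B$, subtracting classes of type (b) removes a minimal such cell. Only larger cells are introduced. The process ends because only finitely many cells of $\Omega$ carry chains of the given degree.

Thus $M$ is spanned by the images of $z^\sharp$ for $z$ of types (a) and (b). By (\ref{vanish}), type (a) contributes dimension at most $|B|\sum_{j\leq p}\dim F^j(Y)$. Again by (\ref{vanish}), type (b) contributes only when $\operatorname{codim}_{JX}P\leq p$, which leaves finitely many $P$. For each of them $d^Y-d^X$ is a fixed vector of $\Lambda$, so the number of cells involved is $o(|B|)$ as $R\to\infty$. Each such cell contributes a bounded dimension. We get
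$$|B|\sum_{j\leq p}\dim F^j(X)\leq|B|\sum_{j\leq p}\dim F^j(Y)+o(|B|),$$
and we let $R\to\infty$.
\end{proof}

\begin{corollary}\label{integral}
Under the hypotheses of Theorem \ref{minimal}, the identity (\ref{diag}) holds in $H^{2n}(X\times X;\Z)$.
\end{corollary}

\begin{proof}
Let $F^j(T)$ be the group of algebraic classes in $H^{2j}(X\times T;\Z)$, modulo the subgroup generated by the composites $\psi\circ\varphi$ with $\varphi\in CH^i(X\times Y)$, $i\leq n$, and $\psi\in CH^{n+j-i}(Y\times T)$. This is a theory with finitely generated values, and $F^j(Y)=0$ for $j\leq n$. Theorem \ref{minimal} gives $F^n(X)\otimes\mathbb F_\ell=0$ for every prime $\ell$. Hence $F^n(X)=0$, and in particular the class of $\Delta_X$ vanishes in it.
\end{proof}

\section{Lawson homology and conjectures on algebraic cycles}
For a smooth projective $n$-fold, the duality of \cite{FL} identifies the Lawson homology group $L_pH_k$ with the morphic cohomology group $L^jH^{2j-l}$, where $j=n-p$ and $l=k-2p$. Chow correspondences act on these groups, compatibly with the map to singular cohomology (see \cite{HL}). They also respect the coniveau filtration $N^\bullet$ \cite{AK2}. So for fixed $l\geq0$ the following are theories:
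$$L^jH^{2j-l},\qquad H^{2j-l},\qquad N^{j-l}H^{2j-l},\qquad CH^j(-,l).$$
So are the Griffiths groups, and the kernel, image and cokernel of $L^jH^{2j-l}\to H^{2j-l}$. The rank of this image is $T_{p,k}$.

\begin{theorem}
Let $X,Y$ be birational smooth projective varieties. Suppose that $X$ is an adjoint model of $Y$, or that $K_X$ is nef over a common projective base. If one of the following holds for $Y$, then it holds for $X$: the Friedlander--Mazur conjecture, the Friedlander--Lawson conjecture, the Grothendieck standard conjecture A, the generalized Hodge conjecture, the integral Hodge conjecture. In the second case we also have, for all $k\geq 2p\geq0$,
$$\sum_{i\geq0}T_{p+i,k+2i}(X)\leq\sum_{i\geq0}T_{p+i,k+2i}(Y).$$
\end{theorem}

\begin{proof}
The inequality is a case of Theorem \ref{minimal}. By Theorem \ref{main} or Corollary \ref{integral}, the identity (\ref{diag}) holds in integral cohomology. So if $F$ is a subquotient theory of singular cohomology, then $F^j(X)$ is a direct summand of $\bigoplus_iF^{j-e_i}(Y)$. Each conjecture asserts the vanishing of such theories, for all $j$ or for $j$ below a bound. With rational coefficients except in the last case, they are, in order:
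\begin{enumerate}
\item $N^{j-l}H^{2j-l}$ modulo the image of $L^jH^{2j-l}$;
\item $H^{2j-l}$ modulo that image, for $j\leq l$;
\item the numerically trivial algebraic classes in $H^{2j}$ (see \cite{Kl});
\item the largest sub-Hodge structure of $H^{2j-l}$ of level at most $l$, modulo $N^{j-l}H^{2j-l}$;
\item the integral Hodge classes in $H^{2j}$ modulo the algebraic ones.\qedhere
\end{enumerate}
\end{proof}

For adjoint models we also reach the groups which cohomology does not see.

\begin{theorem}
Let $X,Y$ be smooth projective varieties such that $X$ is an adjoint model of $Y$.
\begin{enumerate}
\item If all Lawson homology groups of $Y$ have finite rank, or are finitely generated, then the same is true for $X$. This also holds for Chow groups, for higher Chow groups and for Griffiths groups.
\item If $Y$ has trivial Griffiths groups, or a finite dimensional motive in the sense of Kimura, then so does $X$.
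\item Every theory $F$ with values in vector spaces satisfies
$$\sum_j\dim F^j(X)\leq\sum_j\dim F^j(Y)$$
as cardinal numbers. In particular $\sum_p\dim L_pH_{2p+l}(X;\Q)\leq\sum_p\dim L_pH_{2p+l}(Y;\Q)$ for each $l\geq 0$, where $L_pH_k=H_k$ for $p<0$.
\item If $\phi$ is a flip, then $\bigoplus_jF^j(X)$ is a direct summand of $\bigoplus_jF^j(Y)$ for every theory $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
The properties in (1) and (2) are stable under Tate twists, finite sums and direct summands, so Theorem \ref{main}(1) applies. It also gives (3) when the right side is infinite. When the right side is finite, it shows that the left side is finite. Then $\Phi$ and $\Psi$ of Theorem \ref{main}(2) act by matrices over a field of Laurent series, and $\Psi\Phi=1$ gives the inequality. Statement (4) follows from Theorem \ref{main}(3).
\end{proof}

\begin{remark}\label{limits}
For a flop, $\mathsf P_Y\cap(-\mathsf P_X)$ contains nonzero $d$ with $k(d)=0$, and the sum (\ref{inverse}) need not be finite. This is why we do not obtain Wang's conjecture, and why Corollary \ref{integral} is proved only in cohomology. We also do not know whether $h(X)$ is a direct summand of $h(Y)$ itself for every smooth adjoint model $X$.
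\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} D. Arapura and S.-J. Kang, \emph{Coniveau and the Grothendieck group of varieties}, arXiv:math/0506210.
\bibitem{AK2} D. Arapura and S.-J. Kang, \emph{Functoriality of the coniveau filtration}, Canad. Math. Bull. 50 (2007).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{Bu} N. Budur, \emph{Loops and mirrors}, arXiv:2611.14110.
\bibitem{DL} J. Denef and F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999).
\bibitem{Dr} V. Drinfeld, \emph{Infinite-dimensional vector bundles in algebraic geometry: an introduction}, in The Unity of Mathematics, Birkh\"auser, 2006.
\bibitem{FL} E. Friedlander and H. B. Lawson, \emph{Duality relating spaces of algebraic cocycles and cycles}, Topology 36 (1997).
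\bibitem{HL} W. Hu and L. Li, \emph{Lawson homology, morphic cohomology and Chow motives}, Math. Nachr. 284 (2011).
\bibitem{J} Q. Jiang, \emph{On the Chow theory of projectivizations}, J. Inst. Math. Jussieu 22 (2023).
\bibitem{KV} M. Kapranov and E. Vasserot, \emph{Vertex algebras and the formal loop space}, Publ. Math. IHES 100 (2004).
\bibitem{KKPY} L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem{Kaw} Y. Kawamata, \emph{Birational geometry and derived categories}, arXiv:1710.07370.
\bibitem{Kl} S. Kleiman, \emph{The standard conjectures}, in Motives, Proc. Sympos. Pure Math. 55, 1994.
\bibitem{LLW} Y.-P. Lee, H.-W. Lin and C.-L. Wang, \emph{Flops, motives, and invariance of quantum rings}, Ann. of Math. 172 (2010).
\bibitem{McL} M. McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. 191 (2020).
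\bibitem{PS} D. Pomerleano and P. Seidel, \emph{Symplectic cohomology relative to a smooth anticanonical divisor}, arXiv:2408.09039.
\bibitem{Ri} U. Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. 145 (2014).
\bibitem{Ro} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).
\bibitem{SS} M. Satriano and E. Sundbo, \emph{$K$-equivalence and integral cohomology}, arXiv:2601.22085.
\bibitem{Teh} J.-H. Teh, \emph{Motivic integration and projective bundle theorem in morphic cohomology}, arXiv:math/0610672.
\bibitem{W1} C.-L. Wang, \emph{On the topology of birational minimal models}, arXiv:math/9804050.
\bibitem{W2} C.-L. Wang, \emph{$K$-equivalence in birational geometry}, arXiv:math/0204160.
\bibitem{ZZ} N. Zhang and S. Zhang, \emph{Counterexamples to the inequality part of the DK conjecture in every dimension at least three}, arXiv:2612.01502.
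\end{thebibliography}

\end{document}
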